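\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,stmaryrd}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
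\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sewing and Chern classes without rationality]{Sewing and Chern classes of sheaves of coinvariants\\ on $\Mbar_{g,n}$ without rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H10, 17B69, 14C17 (primary), 81R10, 81T40 (secondary)}
\keywords{Vertex algebras, coinvariants, Atiyah algebras, logarithmic conformal field theory, tautological classes}

\begin{abstract}
We describe the sheaves of coinvariants of an arbitrary vertex operator algebra, with their twisted logarithmic $\mathcal{D}$-module structure, to all orders around every nodal curve. We deduce a formula for their Chern characters on $\Mbar_{g,n}$ in terms of tautological classes, valid whenever the sheaves are coherent. It applies to all $C_2$-cofinite vertex operator algebras, rational or not. For these, the sheaf of coinvariants contains a canonical vector bundle satisfying factorization, although the sheaf of conformal blocks need not be locally free.
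\end{abstract}

\maketitle

Modules $M^1,\dots,M^n$ over a vertex operator algebra $V$, placed at the marked points of a curve, determine a space of coinvariants \cite{tuy,bzf}. Damiolini, Gibney and Tarasca \cite{DGT1} proved that these spaces form a quasi-coherent sheaf $\VV=\VV_g(V;M^\bullet)$ on $\Mbar_{g,n}$. For simple modules, they showed that the logarithmic Atiyah algebra $\frac c2\cA_\Lambda+\sum_i a_i\cA_{\Psi_i}$ acts on $\VV$. This gives the Chern character over $\mathcal{M}_{g,n}$ when $\VV$ is a vector bundle there.

Their theorem needs no finiteness or semisimplicity of $V$, but it does not say what the sheaf and the action look like along the boundary. The answer is known when $V$ is rational and $C_2$-cofinite \cite{DGT2}, and more generally under the strong identity condition of \cite{DGK2}. For the basic non-rational examples, such as the triplet algebras, the sheaves are coherent \cite{DGK1} but need not be locally free \cite{Zhang}. Here we give the answer for every $V$.

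Write $J_k(A)$ for the mode of $A\in V$ which lowers degrees by $k$. Let $\fB_N$ be the $V$-bimodule over $\CC[q]/(q^N)$ generated by a vector $\epsilon$ with the relations
\begin{equation}\label{sew}
q^{j}\,J_{i-j}(A)\,\epsilon=q^{i}\,\epsilon\,J_{i-j}(A),\qquad\mbox{for $A\in V$ and $i,j\geq0$.}
\end{equation}
It has a bimodule endomorphism $\theta$ with $[\theta,q]=q$ and $\theta\epsilon=L_0\epsilon$ (\S\ref{Bimod}). When $V$ is $C_2$-cofinite, let $\EE$ be its regular bimodule (\S\ref{Regular}). This is an algebra with an idempotent $1_\alpha$ for each weight $\alpha\in\CC$. We set
\begin{equation}\label{Enu}
1_{\leq\nu}:=\sum_{j\geq0}1_{\nu-j},\qquad \EE_\nu:=\EE1_{\leq\nu}\otimes_{1_{\leq\nu}\EE1_{\leq\nu}}1_{\leq\nu}\EE .
\end{equation}
We prove:

\begin{thm*}
Let $M^1,\dots,M^n$ be admissible modules over a vertex operator algebra $V$. Let $(C,P_\bullet)$ be a stable pointed curve with set of nodes $E$ and normalization $\widetilde C$, and let $\widehat\VV$ be the completion of $\VV_g(V;M^\bullet)$ along the standard smoothing $x_ey_e=q_e$ of $C$.
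\begin{enumerate}
\item One has
\[
\widehat\VV\;\cong\;\varprojlim_N\,\VV\big(M^\bullet\otimes\fB_N^{\otimes E}\big)_{\widetilde C}\,,
\]
and $q_e\partial_{q_e}$, suitably lifted to the Atiyah algebra, acts as $\theta$ on the factor indexed by $e$.
\end{enumerate}
Suppose that $V$ is $C_2$-cofinite and the $M^i$ are finitely generated. Then:
\begin{enumerate}
\setcounter{enumi}{1}
\item The decomposition of $\widehat\VV$ into generalized eigenspaces of these operators is
\[
\widehat\VV\;\cong\;\prod_{\nu\in\CC^E}\VV\Big(M^\bullet\otimes\bigotimes_{e\in E}\EE_{\nu_e}\Big)_{\widetilde C}\,.
\]
\item The sheaf $\VV$ has a canonical locally free subsheaf $\VV^\circ$ on $\Mbar_{g,n}$, preserved by the Atiyah algebra, with fiber $\VV(M^\bullet\otimes\EE^{\otimes E})_{\widetilde C}$ at $C$. It equals $\VV$ on $\mathcal{M}_{g,n}$, and everywhere if $V$ is rational.
\end{enumerate}
\end{thm*}

The modules need not be simple, and $L_0$ may have Jordan blocks. More precise statements are in Theorems \ref{Sewing} and \ref{C2} and Proposition \ref{Conn}. In \emph{(3)} it is not enough to remove torsion or to dualize: for the triplet algebra $\mathcal{W}(2)$ and suitable simple modules, the sheaf of conformal blocks on $\Mbar_{0,6}$ is not locally free (Proposition \ref{Dual}).

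The Theorem determines the Chern character on all of $\Mbar_{g,n}$. For a curve with dual graph $\Gamma$, let $d_\Gamma(\nu)$ be the dimension of the joint generalized $\nu$-eigenspace of the operators $\theta$ in \emph{(1)}. In the $C_2$-cofinite case, this is the dimension of the factor indexed by $\nu$ in \emph{(2)}. Put
\[
m_\Gamma(\nu):=\sum_{S\subseteq E}(-1)^{|S|}\,d_\Gamma(\nu-\chi_S),
\]
where $\chi_S$ is the indicator vector of $S$. Let $\xi_\Gamma\colon\Mbar_\Gamma\to\Mbar_{g,n}$ be the gluing map, and let $\psi'_e,\psi''_e$ be the cotangent classes at the node $e$.

\begin{cor*}
Let $V$ have central charge $c$, and let $M^i$ have conformal dimension $a_i$. If $\VV_g(V;M^\bullet)$ is coherent, for instance if $V$ is $C_2$-cofinite and the $M^i$ are finitely generated, then in $H^*(\Mbar_{g,n},\CC)$
\[
\ch\VV_g(V;M^\bullet)=\exp\Big(\frac c2\lambda+\sum_{i=1}^na_i\psi_i\Big)\sum_{\Gamma,\,\nu}\frac{m_\Gamma(\nu)}{|\Aut\Gamma|}\;\xi_{\Gamma*}\prod_{e}\frac{1-\exp\big(\nu_e(\psi'_e+\psi''_e)\big)}{\psi'_e+\psi''_e}.
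\]
The sum is finite. In particular, the Chern classes of $\VV_g(V;M^\bullet)$ are tautological.
\end{cor*}

For affine Lie algebras at positive integral level this is the formula of \cite{moppz}. For simple, self-contragredient, rational and $C_2$-cofinite $V$ it is that of \cite{DGT3}. Both proofs use the classification of semisimple cohomological field theories, which does not apply here. In general $m_\Gamma(\nu)$ can be negative (\S\ref{Example}). The Chern character of $\VV^\circ$ is given in \S\ref{ChernProof}.

\subsection{Overview}
After fixing notation in \S\ref{Background}, we prove part \emph{(1)} in \S\ref{SewingSection}. A conformal block on an infinitesimal smoothing of $C$ is a vector satisfying \eqref{sew} in a module $W$ attached to the normalization. The main step is to show that $W$, which is defined as a representation of a Lie algebra, is a module over $V$. Earlier work is discussed in \S\ref{Prior}.

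In \S\ref{Local} we attach a graded module to a coherent sheaf with an action of the Atiyah algebra. In \S\ref{C2Section} we compute it for $C_2$-cofinite $V$, by showing that $\fB_N$ is $\oplus_\nu\EE_\nu$ modulo $q^N$. The bimodules $\EE_\nu$ stabilize as $\nu$ grows, and $\VV^\circ$ is the stable part. In \S\ref{Chern} we express the Chern character through the Hilbert series of the graded modules.

\subsection{Future directions}
The Corollary is proved in cohomology, and our argument does not decide whether it holds in the Chow ring. One would also like to know exactly which sheaves are coherent. Zhu's algebra is a space of coinvariants of cyclic admissible modules on $\mathbb{P}^1$. So by \cite{DGRZ}, a simple, strongly finitely generated $V$ has coherent sheaves for \emph{all} finitely generated admissible modules only if it is $C_2$-cofinite. Individual sheaves are coherent more often \cite{DG,AL}, and the Corollary applies to them as well.

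\section{Background}\label{Background}
We recall modules in \S\ref{Modules}, coinvariants in \S\ref{Coinv}, and the action of the Atiyah algebra in \S\ref{Atiyah}.

\subsubsection*{Setting} The ground field is $\CC$, and $2g-2+n>0$. As in \cite{DGT1}, $V=\oplus_{i\geq0}V_i$ has $V_0=\CC|0\rangle$ and conformal vector $\omega$. The boundary of $\Mbar_{g,n}$ is denoted $\Delta$. Local statements about $\Mbar_{g,n}$ refer to \'etale or analytic charts.

\subsection{Modules and bimodules}\label{Modules}
For homogeneous $A\in V$ put $J_k(A):=A_{(\deg A+k-1)}$, and extend linearly. These modes span topologically the Lie algebra
\[
\mathfrak{L}(V)=V\otimes\CC(\!(t)\!)\big/\mathrm{Im}(\partial_t+L_{-1}),
\]
and $[J_k(A),J_l(B)]$ is of the form $J_{k+l}(\cdot)$. A weak $V$-module is the same as a smooth representation of $\mathfrak{L}(V)$ on which $J_0(|0\rangle)=1$ and all the fields
\begin{equation}\label{defect}
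\Theta(A,B;t):=\ {:}Y(A,t)Y(B,t){:}\,-\,Y(A_{(-1)}B,t)
\end{equation}
vanish \cite[\S5.1]{bzf}. An \emph{admissible} module is a $\mathbb{Z}_{\geq0}$-graded one. On it, $L_0-\deg$ is a module endomorphism. We say that the module has \emph{conformal dimension} $a$ if $L_0-\deg-a$ is nilpotent. Simple modules are graded so that $a$ is the lowest weight.

A \emph{bimodule} is a vector space with two commuting weak module structures. We write the first on the left. We write $u\,J_k(A)$ for the action of $J_{-k}(A^*)$ on $u$ in the second, where $A^*:=e^{L_1}(-1)^{L_0}A$.

\subsection{Sheaves of coinvariants}\label{Coinv}
Let $\cC\to\mathrm{Spec}\,R$ be a family of nodal curves with marked points $P_i$ and formal coordinates $t_i$. On the smooth locus, the vertex algebra sheaf $\sV$ is trivialized by any coordinate $t$, and has the connection $\nabla=(\partial_t+L_{-1})\,dt$. It is a union of vector bundles of finite rank. At a node $xy=q$, it is freely generated by sections $\widetilde A$, for $A$ in a basis of $V$, with expansions $x^{L_0}A$ and $y^{L_0}A^*$. The map $\nabla\colon\sV\to\sV\otimes\omega_\cC$ is regular there. This is the form of the construction used in \cite{DGT2,DGK2,Gui}; see \cite[\S8.2]{DGT1}.

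Put $M^\bullet:=\otimes_iM^i$ and $M_R:=M^\bullet\otimes R$. If $\cC\setminus P_\bullet$ is affine, the coinvariants are
\[
\VV(M^\bullet)_\cC:=M_R\big/H^0(\cC\setminus P_\bullet,\sV\otimes\omega_\cC)\cdot M_R,
\]
where a section acts through its Laurent expansions at the $P_i$. Otherwise one first adds marked points carrying the module $V$, and we always assume that this has been done. The construction commutes with base change and descends to the sheaf $\VV=\VV_g(V;M^\bullet)$. We use the same notation for disconnected curves, and for any $R$-module with commuting weak module structures indexed by the marked points.

\subsection{The Atiyah algebra}\label{Atiyah}
Let $\cA$ be the sheaf of logarithmic vector fields equipped with lifts to first-order differential operators on the line bundles $\Lambda,\Psi_1,\dots,\Psi_n$:
\[
0\to\cO H_0\oplus\dots\oplus\cO H_n\to\cA\to\mathcal{T}_{\Mbar_{g,n}}(-\log\Delta)\to0.
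\]
By \cite[Thms~6.1 and 7.1]{DGT1}, $\cA$ acts on $\VV$, with $H_0$ acting as $c/2$ and $H_i$ as the endomorphism $L_0-\deg$ of $M^i$. The proof there applies to all admissible modules; the further hypotheses serve only to make $H_i$ a scalar.

We recall the action. A logarithmic vector field $D$ on the base lifts to a derivation $\widetilde D$ of $\cC\setminus P_\bullet$. If $\widetilde D=D+\sum_pf_{i,p}\,t_i^{p+1}\partial_{t_i}$ at $P_i$, then $D$ acts on $M_R$ by
\begin{equation}\label{action}
D-\sum_{i,p}f_{i,p}\,L_p^{(i)},
\end{equation}
up to a function which depends on the lift of $D$ to $\Lambda$. The commutator of \eqref{action} with a section of $\sV\otimes\omega_\cC$ is its Lie derivative along $\widetilde D$. The Virasoro algebra acts on $\Lambda$ through its identification with the determinant line of $H^0(C\setminus P_\bullet,\cO)\subset\oplus_i\CC(\!(t_i)\!)$. Let $\sV_{\mathrm{vir}}\subset\sV$ be the subbundle spanned by $|0\rangle$ and $\omega$. For smooth $C$, the Virasoro elements given by sections of $\sV_{\mathrm{vir}}\otimes\omega_C$ on $C\setminus P_\bullet$ act trivially on this line \cite[\S\S4.4, 6.2]{DGT1}.

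Along a local branch $q=0$ of $\Delta$, the vector field $q\partial_q$ has a unique lift to $\cA$ which acts by zero on the restrictions of $\Lambda$ and of the $\Psi_i$. For an $\cA$-module $F$, the resulting endomorphism of $F/qF$ is the \emph{residue}. It is independent of coordinates and commutes with $\cA$.

\section{Sewing for arbitrary vertex operator algebras}\label{SewingSection}
In this section we prove part \emph{(1)} of the Theorem. We treat all infinitesimal deformations at once, since this will be needed in \S\ref{Blocks}.

Let $R$ be a finite-dimensional local $\CC$-algebra, and let $\cC$ be a deformation of $(C,P_\bullet)$ over $R$, with coordinates at the marked points. Write the completed local ring at $e\in E$ as $R\llbracket x_e,y_e\rrbracket/(x_ey_e-q_e)$, and choose $N$ with $q_e^N=0$ for all $e$. Since $q_e$ is nilpotent, functions on $U:=\cC\setminus(P_\bullet\cup E)$ have expansions in $R(\!(x_e)\!)$ and $R(\!(y_e)\!)$. Filling in the discs with coordinates $x_e$ and $y_e$ gives a smooth deformation $\widetilde\cC$ of $\widetilde C$. We call the centers of these discs the \emph{sides} of the nodes. Put $\fB:=R\otimes_{\CC[q_e\,:\,e\in E]}\fB_N^{\otimes E}$, and denote its generator again by $\epsilon$.

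\begin{theorem}\label{Sewing}
The map $w\mapsto w\otimes\epsilon$ induces an isomorphism $\VV(M^\bullet)_\cC\cong\VV(M^\bullet\otimes\fB)_{\widetilde\cC}$.
\end{theorem}

The curve $\widetilde\cC\setminus P_\bullet$ is affine. Hence sections on $U$ of a vector bundle on $\widetilde\cC$ approximate given Laurent series at the sides to any order. We refer to this as \emph{approximation}.

\subsection{The bimodule $\fB_N$}\label{Bimod}
Consider the representation of two commuting copies of the Lie algebra of modes, over $\CC[q]/(q^N)$, generated by $\epsilon$ with the relations \eqref{sew}. In either copy, the modes $J_k$ with $k\geq N$ kill $\epsilon$. So every vector is killed by all $J_k(A)$ with $k$ beyond a bound independent of $A$, and the representation is smooth. We define $\fB_N$ as its quotient by the subrepresentation generated by the images of $J_0(|0\rangle)-1$ and of the coefficients of \eqref{defect}, for both copies. Homomorphisms from $\fB_N$ to a bimodule over $\CC[q]/(q^N)$ then correspond to vectors satisfying \eqref{sew}.

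To define $\theta$, let $q$ act on $\fB_N[\hbar]/(\hbar^2)$ as $(1+\hbar)q$. Since $J_kL_0=(L_0+k)J_k$, the vector $(1+\hbar L_0)\epsilon$ satisfies \eqref{sew} for this action. The corresponding homomorphism is $1+\hbar\theta$.

\subsection{The module $W$}\label{ModuleW}
Let $\fg:=H^0(U,\sV\otimes\omega_\cC)/\nabla H^0(U,\sV)$. This Lie algebra acts on $M_R$. Expansion at the sides maps it to the sum $\fl$ of $2|E|$ copies of $\mathfrak{L}(V)\otimes R$. Let $\fl_m\subset\fl$ consist of the series involving only modes $J_k$ with $k\geq m$. Then $\fl=\cup_{m\in\mathbb{Z}}\,\fl_m$ and $[\fl_m,\fl_{m'}]\subseteq\fl_{m+m'}$, and $\fg\to\fl/\fl_m$ is onto by approximation.

Let $W$ be the space of $\CC$-linear maps $\phi\colon M_R\to\CC$ for which there is an $m$ such that $\phi\circ\sigma=0$ whenever $\sigma\in\fg$ has image in $\fl_m$. Given $X\in\fl$, choose $\sigma$ with image in $X+\fl_m$ and set
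\[
X\phi:=-\phi\circ\sigma .
\]
This does not depend on $\sigma$. It lies in $W$, because $\phi\sigma\sigma'=\phi[\sigma,\sigma']+\phi\sigma'\sigma$ vanishes when $\sigma'$ has image in $\fl_{m'}$ with $m'\gg0$. Thus $W$ is a smooth $R$-linear representation of $\fl$, and the evaluation map $M_R\otimes_RW\to\CC$ is $\fg$-invariant.

\begin{lemma}\label{Wmodule}
At each side, the action of $\mathfrak{L}(V)$ makes $W$ a weak $V$-module.
\end{lemma}

\begin{proof}
Choose a differential on $U$ with a simple pole of residue $1$ at the given side, regular at the other sides. By the residue theorem, its product with $|0\rangle$ acts on $M_R$ as $-1$. So $J_0(|0\rangle)$ acts on $W$ as $1$. It remains to show that the fields \eqref{defect} vanish.

Put $T:=M_R\otimes_RW$. Each puncture $Q$ of $U$, whether a marked point or a side, gives fields $Y_Q$ and $\Theta_Q$ on $T$. Let $K$ be a section of $(\sV\otimes\omega_\cC)^{\boxtimes2}$ on $U\times_RU$ with at most a simple pole along the diagonal. In the coordinates $s$ at $Q$ and $t$ at $Q'$, it is a finite sum of terms $A\otimes B\,f(s,t)\,ds\,dt$; we suppress the sum. Here $f\in R\llbracket s,t\rrbracket[s^{-1},t^{-1}]$ if $Q\neq Q'$. If $Q=Q'$, then
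\[
f=\frac{r(t)}{s-t}+f_0(s,t),\qquad\mbox{with } f_0\in R\llbracket s,t\rrbracket[s^{-1},t^{-1}].
\]
Define operators on $T$ by
\[
K_{Q,Q'}:=\Res_s\Res_t f\,Y_Q(A,s)Y_{Q'}(B,t),\qquad K'_{Q,Q'}:=\Res_s\Res_t f\,Y_{Q'}(B,t)Y_Q(A,s),
\]
where $f$ is expanded in $R(\!(s)\!)(\!(t)\!)$ in the first case and in $R(\!(t)\!)(\!(s)\!)$ in the second.

Expanding $K$ at $Q'$ in the second variable alone gives $\sum_m\sigma_m\otimes B\,t^m dt$, with $\sigma_m\in H^0(U,\sV\otimes\omega_\cC)$. So for $u\in T$, the vector $\sum_QK_{Q,Q'}u$ is the finite sum $\sum_m\sigma_m(B_{(m)}u)$, and lies in $\fg T$. Likewise $\sum_{Q'}K'_{Q,Q'}u\in\fg T$. Since $K_{Q,Q'}=K'_{Q,Q'}$ for $Q\neq Q'$, we obtain
\begin{equation}\label{diag}
\sum_Q\big(K_{Q,Q}-K'_{Q,Q}\big)u\in\fg T .
\end{equation}

The expression $\mu(K):=\Res_{s=t}f(s,t)\,Y(A,s-t)B\,ds\,dt$ is independent of the coordinate \cite[\S\S6.5, 19.3]{bzf}, so it defines an element of $\fg$. Its expansion at $Q$ is
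\[
\Big(r(t)\,A_{(-1)}B+\sum_{k\geq0}\frac{1}{k!}(\partial_s^kf_0)(t,t)\,A_{(k)}B\Big)dt .
\]
By the commutator formula, the contribution of $f_0$ to $K_{Q,Q}-K'_{Q,Q}$ is the action of the sum over $k$. The contribution of $r(t)/(s-t)$ is $\Res_t r(t)\,{:}Y_Q(A,t)Y_Q(B,t){:}$. Subtracting $\mu(K)u$ from \eqref{diag} therefore gives
\[
\sum_Q\Res_t\,r(t)\,\Theta_Q(A,B;t)\,u\in\fg T .
\]
The terms at the marked points vanish, since the $M^i$ are $V$-modules. Take $u=w\otimes\phi$, apply the evaluation map, and let $w$ vary. It follows that the sum over the sides of $\Res_t r(t)\,\Theta_Q(A,B;t)\,\phi$ is zero in $W$.

As $U\times_RU$ is affine, the polar part $A\otimes B\,r(t)\,dt$ of $K$ can be any section of $\sV\otimes\sV\otimes\omega_\cC$ on $U$. Each $\Theta_Q(A,B;t)\phi$ is a Laurent series, so by approximation each of its coefficients vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sewing}]
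Let $\fn\subset\fl$ be the image of the formal sections of $\sV\otimes\omega_\cC$ which are regular at the nodes. These are spanned topologically by the $\widetilde A\,x_e^iy_e^j\,dx_e/x_e$. Since $dx_e/x_e=-dy_e/y_e$, such a section acts on a bimodule by
\[
u\mapsto q_e^{j}\,J_{i-j}(A)\,u-q_e^{i}\,u\,J_{i-j}(A).
\]
In particular $\fl_N\subseteq\fn$, and $\fn$ kills $\epsilon$. So the map in the statement is well defined.

The preimage of $\fn$ in $\fg$ is the image of $H^0(\cC\setminus P_\bullet,\sV\otimes\omega_\cC)$. Indeed, suppose that $\sigma-\nabla\eta$ is regular at the nodes, for some Laurent series $\eta$ at the sides. By approximation there is $\eta_0\in H^0(U,\sV)$ with $\eta-\eta_0$ regular at the nodes, and then $\sigma-\nabla\eta_0$ is regular on $\cC\setminus P_\bullet$. Therefore the $\CC$-linear dual of $\VV(M^\bullet)_\cC$ is the space $W^\fn$ of vectors killed by $\fn$.

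Next, let $\Phi$ be a $\fg$-invariant functional on $M_R\otimes_R\fB$. Each $u\in\fB$ is killed by some $\fl_m$, so $u\mapsto\Phi(\,\cdot\otimes u)$ is an $R$-linear, $\fl$-equivariant map $\fB\to W$. Conversely, every such map gives an invariant functional. By Lemma \ref{Wmodule} and the universal property of $\fB_N$, applied to one node at a time, evaluation at $\epsilon$ identifies these maps with $W^\fn$. So the dual of the map in the statement is bijective.
\end{proof}

\subsection{The connection}
Fix formal coordinates on $\widetilde C$ at the marked points and at the sides. The \emph{standard smoothing} is the system of deformations of $C$ over the rings $\CC[q_e:e\in E]/(q_e^N)$ for which $\widetilde\cC$ is the constant family. It is a formal slice transverse to the stratum of $C$, on which the $q_e$ are equations of the branches of $\Delta$. Let $\theta_e$ denote $\theta$ acting on the factor indexed by $e$.

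\begin{proposition}\label{Conn}
On each of these deformations, Theorem \ref{Sewing} identifies $\theta_e$ with the action of a lift of $q_e\partial_{q_e}$ to $\cA$. At the origin, this is the lift defining the residue.
\end{proposition}

\begin{proof}
Choose $\sigma\in H^0(\widetilde C\setminus P_\bullet,\sV_{\mathrm{vir}}\otimes\omega_{\widetilde C})$ which agrees to high order with $\omega\otimes x_e\,dx_e$ at the side $x_e$, and with $0$ at the other sides. In the coinvariants one has $w\otimes L_0\epsilon=-\sigma w\otimes\epsilon$, where $L_0$ acts at $x_e$. Hence $\theta_e$ corresponds to the operator $q_e\partial_{q_e}-\sigma$ on $M_R$. The coefficient of $\omega$ in $\sigma$ is a vector field $\zeta$ on $\widetilde C\setminus P_\bullet$, close to $x_e\partial_{x_e}$ at $x_e$ and to $0$ at the other sides. So $\widetilde D:=q_e\partial_{q_e}+\zeta$ extends over the nodes, and $q_e\partial_{q_e}-\sigma$ has the form \eqref{action}.

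The resulting lift fixes the generators $dt_i$ of the $\Psi_i$. At the origin, $H^0(C\setminus P_\bullet,\cO)$ has finite codimension in $H^0(\widetilde C\setminus P_\bullet,\cO)$, and $\zeta$ acts by zero on the quotient. So $\sigma$ acts in the same way on the determinant lines of $C$ and of $\widetilde C$. On the latter it acts by zero, since $\widetilde C$ is smooth.
\end{proof}

\subsection{Prior work on sewing}\label{Prior}
The relations \eqref{sew} are those satisfied by the sewing element of \cite{tuy,DGT2,Gui}. The fiber at $q=0$ was described for general $V$ in \cite{DGK1,DGK2} using the mode transition algebra, and \cite{DGK2} extends the description to smoothings when that algebra has strong identities. Theorem \ref{Sewing} needs no such condition, because $\fB_N$ is allowed to be non-flat over $\CC[q]/(q^N)$. The bimodule $\fB_N$ is modeled on the Vinberg degeneration of a reductive group, as used in \cite{BG}.

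For $R=\CC$, the module $W$ is the dual fusion product of Gui and Zhang, and Lemma \ref{Wmodule} is due to them \cite{GZ1}. For $C_2$-cofinite $V$, they proved analytically that sewing with $\EE$ produces all conformal blocks on the smooth curves with $q_e\neq0$ \cite{GZ3}. Thus the equality of dimensions implied by part \emph{(3)} of the Theorem is theirs. Zhang \cite{Zhang} showed that the nodal fibers of $\VV$ can have a different dimension, and left open whether a modified definition restores the equality. The bundle $\VV^\circ$ provides one.

\section{Coherent modules over the Atiyah algebra}\label{Local}
Here we describe a coherent $\cA$-module $F$ near a point $p\in\Mbar_{g,n}$. The branches of $\Delta$ through $p$ are indexed by the set $E$ of nodes. Choose formal coordinates $q_e,z_k$ at $p$ such that $q_e=0$ is the branch $e$, and trivialize $\Lambda$ and the $\Psi_i$. Then the $\partial_{z_k}$ and $\theta_e:=q_e\partial_{q_e}$ act as commuting operators on the completion $\widehat F_p$. Taylor's formula identifies $\widehat F_p$ with $F'\llbracket z\rrbracket$, where $F':=\widehat F_p/(z)\widehat F_p$. Let $F_\nu\subseteq F'$ be the joint generalized eigenspace of the $\theta_e$ for $\nu\in\CC^E$.

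\begin{lemma}\label{Graded}
\begin{enumerate}
\item The sum $\oplus_\nu F_\nu$ is a finitely generated graded $\CC[q_e:e\in E]$-module with completion $F'$. It is free if and only if $F$ is free at $p$. The functors $F\mapsto F_\nu$ are exact.
\item For each branch $e$ and each $h\in\mathbb{R}$, there is a canonical coherent $\cA$-submodule of $F$ near $p$, equal to $F$ off the branch, whose graded module is the sum of the $F_\nu$ with $\re\nu_e\geq h$.
\end{enumerate}
\end{lemma}

We call the submodule in \emph{(2)} the \emph{truncation} of $F$ at $h$ along $e$.

\begin{proof}
(1) Let $\fm$ be the ideal generated by the $q_e$. The joint eigenvalues on $\fm^kF'/\fm^{k+1}F'$ arise from those on $F'/\fm F'$ by adding vectors in $\mathbb{Z}_{\geq0}^E$ with sum $k$. So each generalized eigenspace of the finite-dimensional space $F'/\fm^kF'$ stabilizes as $k$ grows, and $F'=\prod_\nu F_\nu$. Homogeneous lifts of a basis of $F'/\fm F'$ generate $\oplus_\nu F_\nu$. The remaining assertions follow.

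(2) The residue satisfies a polynomial equation with constant coefficients on $\widehat F_p/q_e\widehat F_p$, hence on $F/q_eF$ near $p$. Replace $F$ by the preimage of the sum of its generalized eigenspaces for eigenvalues of real part at least $h$. After $k$ such steps, the graded module is
\[
q_e^k\bigoplus_\nu F_\nu+\bigoplus_{\re\nu_e\geq h}F_\nu .
\]
As $\re\nu_e$ is bounded below, the process becomes stationary at $p$, and so near $p$.
\end{proof}

The numbers $\dim F_\nu$ can be read off from the quotients $\fm^kF'/\fm^{k+1}F'$. Neither they nor the truncations change if the $\theta_e$ are replaced by commuting operators which, modulo each power of $\fm$, differ from them by functions in $\fm$. In particular, they are independent of our choices. By Proposition \ref{Conn}, for $F=\VV$ they may be computed with the operators $\theta_e$ of \S\ref{SewingSection}.

\section{The $C_2$-cofinite case}\label{C2Section}
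In this section $V$ is $C_2$-cofinite and the $M^i$ are finitely generated. There are then finitely many simple modules. Every weak module $M$ is a union of submodules of finite length, and is the direct sum of its generalized $L_0$-eigenspaces $M_{[\alpha]}$. These are finite-dimensional if $M$ has finite length \cite{ABD,Miy,Huang}. The sheaf $\VV$ is coherent: see \cite{DGK1,Gui} for simple modules, and use right exactness in general.

A \emph{block} is a class of simple modules for the equivalence relation generated by non-split extensions. Every weak module is canonically a direct sum $\oplus_bM^b$ over the blocks. The conformal dimensions in a block $b$ are congruent modulo $\mathbb{Z}$, and we let $h_b$ be the one with largest real part. Parts \emph{(2)} and \emph{(3)} of the Theorem follow from:

\begin{theorem}\label{C2}
At a curve $C$, the graded module of $\VV$ is given by
\[
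\VV_\nu=\VV\big(M^\bullet\otimes\textstyle\bigotimes_e\EE_{\nu_e}\big)_{\widetilde C}\,,
\]
with $q_e$ induced by the natural map $\EE_{\nu_e}\to\EE_{\nu_e+1}$. There is a canonical locally free $\cA$-submodule $\VV^\circ\subseteq\VV$ whose fiber at $C$ is
\begin{equation}\label{fiber}
\bigoplus_{(b_e)_{e\in E}}\VV\big(M^\bullet\otimes\textstyle\bigotimes_e\EE^{b_e}\big)_{\widetilde C}\,.
\end{equation}
On each summand, the residue along $e$ has the single eigenvalue $h_{b_e}$. One has $\VV^\circ=\VV$ on $\mathcal{M}_{g,n}$, and on $\Mbar_{g,n}$ if simple modules in the same block always have the same conformal dimension.
\end{theorem}

\subsection{The regular bimodule}\label{Regular}
The following algebra is studied in \cite{MNT,GZ5}. For $\beta-\alpha\in\mathbb{Z}$, let $\EE_{\alpha\beta}$ be the space of natural maps $M_{[\beta]}\to M_{[\alpha]}$ of the form $J_{\beta-\alpha}(A)$, where $M$ runs over all weak modules. Put $\EE:=\oplus\,\EE_{\alpha\beta}$.

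On vectors killed by all $J_k$ with $k\geq N$, a product of two modes equals a single mode, by a formula which depends only on the two modes and on $N$ \cite[Prop.~4.5.7]{LL}. Since weights are bounded below uniformly in $M$, composition makes $\EE$ an algebra. It has orthogonal idempotents $1_\alpha\in\EE_{\alpha\alpha}$, given by $J_0(|0\rangle)$, and the sum in \eqref{Enu} is finite. Weak $V$-modules are the same as left $\EE$-modules with $M=\oplus_\alpha1_\alpha M$, and then $1_\alpha M=M_{[\alpha]}$. Passing to contragredients, the rule $u\,J_k(A)=J_{-k}(A^*)u$ identifies weak modules with right $\EE$-modules in the same way. So $\EE$ and $\EE_\nu$ are bimodules, and $\EE=\oplus_b\EE^b$ as an algebra.

\begin{lemma}\label{Stable}
The bimodule $\EE^b_\nu$ vanishes unless some simple module in $b$ has conformal dimension in $\nu-\mathbb{Z}_{\geq0}$. If $\nu\in h_b+\mathbb{Z}_{\geq0}$, multiplication is an isomorphism $\EE^b_\nu\to\EE^b$.
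\end{lemma}

\begin{proof}
The first claim is clear. For the second, $1_{\leq\nu}$ kills the module $\EE^b/\EE^b1_{\leq\nu}\EE^b$, but it kills no simple module in $b$. So this quotient is zero, and multiplication is onto. Write the component of $1_\alpha$ in $\EE^b$ as $\sum_ku_kv_k$, with $u_k\in\EE^b1_{\leq\nu}$ and $v_k\in1_{\leq\nu}\EE^b$. Any $u\otimes v\in1_\alpha\EE^b_\nu$ then equals $\sum_ku_k\otimes v_kuv$, which proves injectivity.
\end{proof}

\begin{proposition}\label{Rees}
One has $\fB_N\cong\oplus_\nu\,\EE_\nu/q^N\EE_{\nu-N}$, where $q$ acts by the natural maps $\EE_\nu\to\EE_{\nu+1}$. On the summand indexed by $\nu$, the operator $\theta-\nu$ is nilpotent.
\end{proposition}

\begin{proof}
The bimodule $\EE_\nu$ is generated by the vectors $1_\alpha\otimes1_\alpha$ of weights $(\alpha,\alpha)$, for $\alpha\in\nu-\mathbb{Z}_{\geq0}$. The defining relations are $u(1_\beta\otimes1_\beta)=(1_\alpha\otimes1_\alpha)u$, for $u\in\EE_{\alpha\beta}$. Hence $\oplus_\nu\EE_\nu$ is generated over $\CC[q]$ by vectors $\epsilon_\alpha\in\EE_\alpha$ of weights $(\alpha,\alpha)$, with defining relations
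\begin{equation}\label{components}
q^{\nu-\beta}\,J_{\beta-\alpha}(A)\,\epsilon_\beta=q^{\nu-\alpha}\,\epsilon_\alpha\,J_{\beta-\alpha}(A),\qquad\mbox{for $\alpha,\beta\in\nu-\mathbb{Z}_{\geq0}$.}
\end{equation}
By Lemma \ref{Stable}, only finitely many $\epsilon_\alpha$ are non-zero modulo $q^N$.

On the other hand, a vector $\epsilon$ satisfying \eqref{sew} has $L_0\epsilon=\epsilon L_0$. So it is a finite sum of vectors $\epsilon_\alpha$ of weights $(\alpha,\alpha)$. The component of weights $(\alpha,\beta)$ of \eqref{sew} is \eqref{components}, with $\nu=\alpha+i=\beta+j$. The two bimodules therefore have the same universal property. Finally, $\theta-\nu$ acts on the generator $q^{\nu-\alpha}\epsilon_\alpha$ as $L_0-\alpha$.
\end{proof}

\subsection{Blocks along the boundary}\label{Blocks}
Fix a node $xy=q$ in Theorem \ref{Sewing}. The decomposition $\fB_N=\oplus_b\fB_N^b$ at that node induces a decomposition of $\VV(M^\bullet)_\cC$. We show that these decompositions vary algebraically.

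\begin{lemma}\label{BlockLemma}
Let $q=0$ be a local branch of $\Delta$, with a chosen side $x$ of the corresponding node. Then $\VV/q^N\VV$ is canonically a direct sum of $\cA$-submodules indexed by blocks. On every Artinian subscheme, this induces the decomposition above.
\end{lemma}

\begin{proof}
First, over an Artinian base the decomposition does not depend on the coordinates $x,y$. Dually, it is induced on $W^\fn$ by the block decomposition of $W$ at the side $x$. The space $W$ and the action of $\fl$ are intrinsic, since the $\fl_m$ are cofinal with the images of the formal sections vanishing to high order at the nodes. Two choices of coordinates thus give two decompositions of $W$ into $R$-linear $\fl$-submodules. They commute, as block decompositions are preserved by endomorphisms. A non-zero joint summand, with labels $(b,b')$, has a non-zero submodule killed by the maximal ideal of $R$. On this submodule the two $V$-module structures differ by a change of coordinate over $\CC$, so they are isomorphic by Huang's formula \cite[\S7.3]{bzf}. Hence $b=b'$.

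The component $\epsilon^b\in\fB_N^b$ is obtained from $\epsilon$ by applying polynomials in $L_0$ and elements of the $\EE_{\alpha\alpha}$. So $\epsilon^b=J_0(A)\epsilon$ for some $A\in V$. Now let $\cC$ be the family over the subscheme $q^N=0$ of a small affine chart. As $\cC\setminus P_\bullet$ is affine, there is a section $\sigma$ of $\sV\otimes\omega_\cC$, regular away from $P_\bullet$ and from the given node, whose expansion there differs from $(x^{L_0}A\,dx/x,\,0)$ by a regular section. On each Artinian subscheme one has $-\sigma w\otimes\epsilon=w\otimes\epsilon^b$ in the coinvariants. By coherence and Krull's intersection theorem, $-\sigma$ descends to $\VV/q^N\VV$ and defines the required projector.

It remains to see that this projector commutes with $\cA$. Let $D$ be a logarithmic coordinate vector field, so that $Dq=\kappa q$ with $\kappa\in\{0,1\}$. Choose $\widetilde D$ with $\widetilde Dx=\kappa x$ and $\widetilde Dy=0$ to high order at the node. The section $x^{L_0}A\,dx/x$ is invariant under rescaling $x$. So the Lie derivative of $\sigma$ along $\widetilde D$ is regular at the node, and acts by zero on coinvariants.
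\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
The formula for $\VV_\nu$ follows from Theorem \ref{Sewing}, Propositions \ref{Conn} and \ref{Rees}, and right exactness of coinvariants.

Take $N$ larger than the real parts of all differences of conformal dimensions. Let $\VV^\circ$ consist of the sections whose $b$-component in $\VV/q^N\VV$ lies in the truncation at $\re h_b$, for every local branch $q=0$ and every block $b$. This does not depend on $N$. It does not depend on the choice of sides either, since exchanging them replaces $b$ by the contragredient block, which has the same $h_b$. By Lemmas \ref{Graded} and \ref{BlockLemma}, $\VV^\circ$ is a coherent $\cA$-submodule. By Lemma \ref{Stable}, its graded module at $C$ is
\[
\bigoplus_{(b_e)}\ \bigoplus_{\nu_e\in h_{b_e}+\mathbb{Z}_{\geq0}}\VV\big(M^\bullet\otimes\textstyle\bigotimes_e\EE^{b_e}\big)_{\widetilde C}\,,
\]
with the $q_e$ acting by identity maps. This is the free module on \eqref{fiber}. If each block has a single conformal dimension, Lemma \ref{Stable} shows that nothing has been removed.
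\end{proof}

For rational $V$, each block consists of one simple module $S$, and $\EE^b=S\otimes S'$, with $S'$ the contragredient. In that case Theorem \ref{C2} reduces to the factorization and local freeness proved in \cite{DGT2}.

\subsection{An example}\label{Example}
For modules of finite length, the dual of $\VV(X_1\otimes X_2\otimes X_3)_{\mathbb{P}^1}$ is $\Hom(X_1\boxtimes X_2,X_3')$, where $\boxtimes$ is the fusion product. Equivalently,
\begin{equation}\label{three}
\VV(X_1\otimes X_2\otimes X_3)_{\mathbb{P}^1}=X_3\otimes_\EE(X_1\boxtimes X_2).
\end{equation}

Let $V=\mathcal{W}(2)$. We use the following facts from \cite{AM,NT,TW}. The simple modules are $V,\Pi,T_+,T_-$, of conformal dimensions $0,1,-\frac18,\frac38$, and $\{V,\Pi\}$ is a block. The tensor category is rigid, with duals given by contragredients, so $\boxtimes$ is exact. One has $\Pi\boxtimes\Pi\cong V$. The module $\mathsf{P}:=T_+\boxtimes T_-$ is the projective cover of $\Pi$. It is self-contragredient, with Loewy layers $\Pi$, $V^{\oplus2}$, $\Pi$.

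At a point of $\Mbar_{0,4}$ where each component carries $T_+$ and $T_-$, Theorem \ref{C2} and \eqref{three} give
\[
\VV_\nu=\mathsf{P}1_{\leq\nu}\otimes_{1_{\leq\nu}\EE1_{\leq\nu}}1_{\leq\nu}\mathsf{P}.
\]
As $\EE_{00}$ acts by scalars on $\mathsf{P}_{[0]}\cong\CC^2$, one has $d_\Gamma(0)=4$. For integers $\nu\geq1$, one has $d_\Gamma(\nu)=\dim\mathrm{End}(\mathsf{P})=2$. Hence $m_\Gamma(0)=4$ and $m_\Gamma(1)=-2$, and $\VV$ has torsion. The next statement shows that torsion is not the only obstruction to local freeness.

\begin{proposition}\label{Dual}
The dual of $\VV_0(\mathcal{W}(2);T_+,T_-,T_+,T_-,T_+,T_-)$ is not locally free on $\Mbar_{0,6}$.
\end{proposition}

\begin{proof}
Let $C$ consist of a central line with three tails, each carrying $T_+$ and $T_-$. Put $\mathsf{P}_\nu:=\EE_\nu\otimes_\EE\mathsf{P}$. This vanishes unless $\nu\in\mathbb{Z}_{\geq0}$, and equals $\mathsf{P}$ for $\nu\geq1$. The image of $\mathsf{P}_0$ in $\mathsf{P}$ is generated by $\mathsf{P}_{[0]}$, so it is the radical. By Theorem \ref{C2}, $\VV_\nu$ is dual to $\Hom(\mathsf{P}_{\nu_1}\boxtimes\mathsf{P}_{\nu_2}\boxtimes\mathsf{P}_{\nu_3},V)$.

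Let $H:=\Hom(\mathsf{P}^{\boxtimes3},V)$, and let $U_i\subset H$ consist of the maps which factor through $\mathsf{P}\to\Pi$ in the $i$-th slot. For $\mu\in\{0,1\}^3$, the part of degree $-\mu$ of the $\CC[q_1,q_2,q_3]$-dual of $\oplus_\nu\VV_\nu$ is the subspace $\cap_{\mu_i=1}U_i$ of $H$. If this dual were free, then $H$ would have a basis containing bases of $U_1,U_2,U_3$. For $i\neq j$ one has $U_i\cap U_j\cong\Hom(\mathsf{P},V)=0$. So the sum $U_1+U_2+U_3$ would be direct.

Filter $\mathsf{P}^{\boxtimes3}$ by the product of the radical filtrations, and let $X$ be the quotient formed by the top two layers. It is an extension of $\Pi$ by three copies of $V^{\oplus2}$, one for each slot. For each copy, the connecting map $\Hom(V^{\oplus2},V)\to\Ext^1(\Pi,V)\cong\CC^2$ is bijective, as it is for the top two layers of $\mathsf{P}$. Thus
\[
\Hom(X,V)=\{(u_1,u_2,u_3)\in(\CC^2)^3\mid u_1+u_2+u_3=0\},
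\]
and this subspace of $H$ meets $U_i$ in the locus $u_i=0$. The vectors $(0,u,-u)$, $(-u,0,u)$ and $(u,-u,0)$ add up to zero, so the sum is not direct.
\end{proof}

\section{Chern classes on $\Mbar_{g,n}$}\label{Chern}
Let $F$ be a coherent $\cA$-module on which $H_j-a_j$ is nilpotent for some $a_j\in\CC$, $0\leq j\leq n$. Put $\ell:=a_0\lambda+\sum_{i\geq1}a_i\psi_i$. At a point $p$, introduce a variable $\delta_e$ for each branch, and set
\[
P_p(F):=\prod_e\big(1-\exp(-\delta_e)\big)\sum_\nu\dim F_\nu\,\exp(-\nu\cdot\delta)=\sum_\nu m_p(\nu)\exp(-\nu\cdot\delta).
\]
The product is expanded formally in the symbols $\exp(-\nu\cdot\delta)$. The last sum is finite by Lemma \ref{Graded} and Hilbert's syzygy theorem, so $P_p(F)$ is a power series in the $\delta_e$.

\begin{theorem}\label{ChernGeneral}
The integers $m_p(\nu)=m_\Gamma(\nu)$ depend only on the dual graph $\Gamma$ of $p$, and
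\[
\ch F=\exp(\ell)\sum_{\Gamma,\,\nu}\frac{m_\Gamma(\nu)}{|\Aut\Gamma|}\;\xi_{\Gamma*}\prod_{e}\frac{1-\exp\big(\nu_e(\psi'_e+\psi''_e)\big)}{\psi'_e+\psi''_e}\ \in H^*(\Mbar_{g,n},\CC).
\]
\end{theorem}

For vector bundles with an untwisted connection and a simple normal crossing divisor, this is the residue formula of \cite[Appendix B]{EV}. Fakhruddin \cite{Fakh} applied that formula to affine Lie algebras in genus zero. We need to allow twists, self-intersections of $\Delta$, and sheaves which are not locally free.

Below, $\iota\colon Z=[\Mbar_\Gamma/\Aut\Gamma]\to\Mbar_{g,n}$ is the normalization of the closure of a stratum. At $z\in Z$, the branches through $\iota(z)$ split into the set $E_0$ of those containing the germ of $Z$, and the set $E_1$ of those transverse to it.

\subsection{Reduction to vector bundles on strata}
Call $F$ \emph{elementary} if $F=\iota_*G$, where $G$ is a vector bundle on some $Z$, and the eigenvalues of the residues along all transverse branches have real parts in one interval $[h,h+1)$.

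\begin{lemma}\label{Devissage}
In the Grothendieck group of $\cA$-modules as above, every class is an integral combination of classes of elementary modules.
\end{lemma}

\begin{proof}
The ideals of strata are preserved by $\cA$. On each open stratum the restriction of $F$ locally has a connection, so it is locally free. Hence the support of $F$ is a union of strata. Choose one which is open in the support, and let $Z$ be the normalization of its closure.

Let $G\subseteq\iota^*F$ be the truncation at $h$ along all transverse branches. At a given point, the graded module of $\iota^*F$ is finitely presented. So for $h\gg0$ and $e\in E_1$, multiplication by $q_e$ is bijective from each degree with $\re\nu_e\geq h$ to the next. The graded module of $G$ is then free over $\CC[q_e:e\in E_1]$, on generators with $\re\nu_e\in[h,h+1)$. This property is open on $Z$ and persists as $h$ grows. So $\iota_*G$ is elementary for $h\gg0$.

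The cokernels of $F\to\iota_*\iota^*F$ and of $\iota_*G\to\iota_*\iota^*F$ have smaller support than $F$. The kernel of the first map has smaller generic length than $F$ along the chosen stratum. We conclude by induction on the support and on this length.
\end{proof}

\subsection{Thom forms}
The normalization of $\Delta$ is immersed in $\Mbar_{g,n}$, and the immersion extends to a local isomorphism on a tubular neighborhood. There we choose a smooth function $\rho$ which is locally $|q|^2$ times a positive function, where $q$ is an equation of the divisor, and which equals $1$ outside a thin compact neighborhood of the divisor. In a chart this gives a function $\rho_e$ for each branch. By the Poincar\'e--Lelong formula, $\tau_e:=\frac{\sqrt{-1}}{2\pi}\,\bar\partial\partial\log\rho_e$ extends to a smooth Thom form for that branch.

A \emph{compatible system} on $Z$ assigns to each $z\in Z$ a power series $Q_z$ in the $\delta_e$, $e\in E_0\sqcup E_1$. We require that, for $z'$ near $z$, the series $Q_{z'}$ arise from $Q_z$ by setting $\delta_e=0$ for the branches which miss $\iota(z')$. (These are the piecewise polynomials of logarithmic intersection theory \cite{MPS}, completed.) By compactness, we may take the neighborhood above so thin that the branches whose forms are non-zero near a given point meet close to that point. The forms $Q_z(\tau)$ then glue to a closed form $Q(\tau)$ on a tubular neighborhood of $Z$.

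Define a compatible system on $\Mbar_{g,n}$ by summing over the local sheets of $Z$:
\[
(\iota_!Q)_p:=\sum_{z\mapsto p}Q_z\prod_{e\in E_0}\delta_e .
\]
Since $\prod_{e\in E_0}\tau_e$ is a Thom form for $Z$, one has in cohomology
\begin{equation}\label{Thom}
[(\iota_!Q)(\tau)]=\iota_*[Q(\tau)].
\end{equation}

\begin{lemma}\label{ChernWeil}
The series $P_p(F)$ form a compatible system $P(F)$, and $\ch F=\exp(\ell)\,[P(F)(\tau)]$.
\end{lemma}

\begin{proof}
Both $\ch F$ and $P_p(F)$ are additive, so by Lemma \ref{Devissage} we may assume that $F=\iota_*G$ is elementary. Local generators $s_0,\dots,s_n$ of $\Lambda,\Psi_1,\dots,\Psi_n$ turn the action of $\cA$ into an integrable logarithmic connection $\mathsf{D}$.

For $e\in E_0$, the residue is a flat endomorphism $R_e$ of $G$. For $e\in E_1$, no two eigenvalues of the residue differ by a non-zero integer. Under this condition there are local analytic frames in which the connection matrix is $\sum_eR_e\,dq_e/q_e$, with constant commuting $R_e$ \cite[II.5]{Del}. The same condition implies that $R_e$ is the only flat endomorphism extending the residue. A change of the $s_j$ or of coordinates alters $\mathsf{D}$ by multiples of the $H_j$ and of the $R_e$ with $e\in E_0$, and these commute with all residues. So $R_e$ is well defined near its branch.

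The expression
\[
\mathsf{D}+\sum_jH_j\,\partial\log\|s_j\|^2-\sum_{e\in E_0\sqcup E_1}R_e\,\partial\log\rho_e,
\]
formed with Hermitian metrics on the line bundles, does not depend on the $s_j$. All its residues cancel, so it is a smooth connection on $G$ over $Z$. Its curvature, multiplied by $\frac{\sqrt{-1}}{2\pi}$, is $\sum_jH_j\gamma_j-\sum_eR_e\tau_e$, where the $\gamma_j$ are the Chern forms of the line bundles. The nilpotent parts of the $H_j$ do not affect traces. Therefore
\[
\ch G=\exp(\ell)\,[Q(\tau)],\qquad\mbox{where } Q_z:=\mathrm{tr}\Big(\exp\big(-\textstyle\sum_e\delta_eR_e\big)\,\Big|\,G_z\Big).
\]
The system $Q$ is compatible. Since the graded modules of $G$ are free over $\CC[q_e:e\in E_1]$,
\[
P(\iota_*G)=\iota_!\Big(Q\prod_{e\in E_0}\frac{1-\exp(-\delta_e)}{\delta_e}\Big).
\]
The product represents the inverse Todd class of the normal bundle of $\iota$. The claim follows from \eqref{Thom} and the Grothendieck--Riemann--Roch theorem for $\iota$.
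\end{proof}

\subsection{The graph sum}\label{ChernProof}
\begin{proof}[Proof of Theorem \ref{ChernGeneral}]
Compatibility shows that $m_p(\nu)$ is constant along strata. Sort the monomials of $P_p(F)$ by the set of variables which occur in them. This gives $P(F)=\sum_\Gamma\iota_!Q^\Gamma$, where
\[
Q^\Gamma=\sum_\nu m_\Gamma(\nu)\prod_{e\in E_0}\frac{\exp(-\nu_e\delta_e)-1}{\delta_e}.
\]
For $e\in E_0$, the pullback of $\tau_e$ to $\Mbar_\Gamma$ represents $-\psi'_e-\psi''_e$. Now apply Lemma \ref{ChernWeil} and \eqref{Thom}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take $F=\VV$ and $a_0=c/2$. By Theorem \ref{Sewing}, Proposition \ref{Conn} and the last paragraph of \S\ref{Local}, one has $\dim\VV_\nu=d_\Gamma(\nu)$. This gives the formula. A rational cohomology class in the complex span of the tautological classes is tautological.
\end{proof}

For $C_2$-cofinite $V$, take $F=\VV^\circ$, and let $r_\Gamma(b)$ be the dimension of the summand of \eqref{fiber} indexed by $b=(b_e)$. Then
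\[
\ch\VV^\circ=\exp\Big(\frac c2\lambda+\sum_{i=1}^na_i\psi_i\Big)\sum_{\Gamma,\,b}\frac{r_\Gamma(b)}{|\Aut\Gamma|}\;\xi_{\Gamma*}\prod_{e}\frac{1-\exp\big(h_{b_e}(\psi'_e+\psi''_e)\big)}{\psi'_e+\psi''_e}.
\]

\subsection{Remark}
By compatibility, contracting an edge $e$ of $\Gamma$ amounts to summing $m_\Gamma(\nu)$ over $\nu_e$. In particular, $\sum_\nu m_\Gamma(\nu)$ is the rank of $\VV$ for every $\Gamma$. Moreover, all the coefficients are determined by those of the trivalent graphs with rational vertices. So for every $C_2$-cofinite $V$, the Chern classes in all genera are determined by $c$, the weight gradings of the modules, and the coinvariants on the three-pointed line.

\end{document}
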